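\documentclass[a4paper,12pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{a4wide}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\numberwithin{equation}{section}

\newcommand{\E}{\mathbb{E}}
\newcommand{\bP}{\mathbb{P}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\sM}{\mathsf{M}}
\newcommand{\ep}{\varepsilon}
\newcommand{\gam}{\gamma}
\newcommand{\del}{\delta}
\newcommand{\sig}{\sigma}
\newcommand{\om}{\omega}
\newcommand{\Lam}{\Lambda}
\newcommand{\ol}{\overline}
\DeclareMathOperator{\BB}{BB}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\Ent}{Ent}
\DeclareMathOperator{\Flat}{flat}

\begin{document}
\title[Optimal rate of nonconvex stochastic homogenization]
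{The optimal rate of stochastic homogenization for nonconvex weakly coupled systems of Hamilton--Jacobi equations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study systems of Hamilton--Jacobi equations with fast switching in a medium generated by independent uniform random variables. The Hamiltonians are Lipschitz and coercive, no convexity is assumed, and single equations are included. We prove homogenization in every dimension. In dimensions two and higher, the worst-case error lies between two negative powers of the inverse Busy Beaver function of $1/\ep$. Thus there is a rate of convergence valid for the whole class, but there is no computable one. We also show that the minima of the effective Hamiltonians of computable systems are exactly the left-computable real numbers. When the effective Hamiltonian is nowhere too flat, the error is bounded by a negative power of $|\log\ep|$.
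\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}
This paper is concerned with the speed of convergence, as $\ep\to0$, of the viscosity solution $u^\ep=(u_1^\ep,\dots,u_m^\ep)$ of
\[
({\rm C}_\ep)\qquad
\begin{cases}
\displaystyle (u_i^\ep)_t+H_i\Big(\frac x\ep,Du_i^\ep,\om\Big)+\frac1\ep\sum_{k=1}^m c_{ik}(u_i^\ep-u_k^\ep)=0&\text{in }\R^n\times(0,\infty),\\
u_i^\ep(\cdot,0)=f_i&\text{on }\R^n,
\end{cases}
\]
where $i=1,\dots,m$. The constants $c_{ik}\ge0$ are the jump rates of an irreducible Markov chain, whose invariant probability we denote by $(\lambda_i)$. The case $m=1$ is allowed. The medium $\om=(\om_z)_{z\in\Z^n}$ consists of independent variables, each uniformly distributed on $[0,1]$.

For an integer $L\ge1$, let $\cH_L$ be the class of all $H=(H_1,\dots,H_m)$ with the following properties, for all values of the arguments.
\begin{itemize}
\item[(A1)] (Coercivity) $L^{-1}|p|-L\le H_i(y,p,\om)\le L(1+|p|)$.
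\item[(A2)] (Lipschitz continuity and locality)
\[
|H_i(y,p,\om)-H_i(y',p',\om')|\le L\Big(|y-y'|+|p-p'|+\sup_{|z-y|\le L}|\om_z-\om_z'|\Big).
\]
\item[(A3)] (Stationarity) $H_i(y+z,p,\om)=H_i(y,p,\om_{\cdot+z})$ for $z\in\Z^n$.
\end{itemize}
The datum $f=(f_1,\dots,f_m)$ is called \emph{admissible} if each $f_i$ is $1$-Lipschitz and $|f_i-f_k|\le1$. All differential inequalities are understood in the viscosity sense.

\subsection{Background: Switching Games in a Random Medium}
If the $H_i$ are convex in $p$, then $u_i^\ep$ is the value of a control problem whose mode jumps at the rates $c_{ik}/\ep$. Without convexity it is the value of a two-player game with the same jumps. Coercivity means that the minimizing player can travel anywhere at a cost proportional to the distance.

Suppose that some finite pattern of the medium is a trap: once inside, the minimizer can keep the play there forever at an unusually low running cost. However improbable the pattern is, it occurs somewhere. It then affects the limit as $\ep\to0$, typically by creating a flat part of the effective Hamiltonian. Convergence cannot set in before $1/\ep$ is large enough for a trap to be seen, so one needs to know how large the smallest trap can be. We show that the second player can be made to inspect the pattern, in such a way that it is a trap only if it records a complete halting computation. This picture guides Section \ref{sec:machine}, although the proofs use only sub- and supersolutions.

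\subsection{Main Results}
Periodic homogenization of Hamilton--Jacobi equations began with Lions, Papanicolaou and Varadhan \cite{LPV}. Capuzzo-Dolcetta and Ishii \cite{CDI} obtained the rate $O(\ep^{1/3})$. Tran and Yu \cite{TY} improved it to $O(\ep)$ in the convex case, and Cooperman \cite{Co} showed that $O(\ep)$ fails without convexity. Mitake and Tran \cite{MT} treated $({\rm C}_\ep)$ with periodic, possibly nonconvex Hamiltonians. They identified the initial layer, proved the rate $O(\ep^{1/3})$ and studied flat parts of the effective Hamiltonian. Their work is our starting point.

In stationary ergodic media, convex equations homogenize by the theorems of Souganidis \cite{So2} and of Rezakhanlou and Tarver \cite{RT}; see Fehrman \cite{Fe} for convex systems. Armstrong, Cardaliaguet and Souganidis \cite{ACS} proved algebraic rates for level-set convex equations with a finite range of dependence. On the flat part they need a polynomial lower bound on a tail of the law, and they show that laws with thin tails give arbitrarily slow convergence.

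Nonconvex equations homogenize in dimension one \cite{ATY,Gao} and in some structured classes \cite{QTY}, but not in general \cite{Zi,FeS}; a recent overview is given in \cite{Jin}. Under independence assumptions, homogenization and algebraic rates are known for positively homogeneous Hamiltonians \cite{AC}, for star-shaped sublevel sets \cite{FeS}, and for games with a preferred direction \cite{GZ,DSZ}. We know of no published homogenization theorem or rate for the full class $\cH_L$ when $n\ge2$, even for $m=1$.

To state our results, write $(Au)_i=\sum_kc_{ik}(u_i-u_k)$ and $\ol f=\sum_i\lambda_if_i$. Given $\ol H$, let $u$ solve
\begin{equation}\label{eq:limit}
u_t+\ol H(Du)=0\quad\text{in }\R^n\times(0,\infty),\qquad u(\cdot,0)=\ol f .
\end{equation}
Following \cite{MT}, we account for the initial layer through the matched solution
\[
\hat u^\ep_i(x,t):=u(x,t)+\big(e^{-tA/\ep}f(x)\big)_i-\ol f(x).
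\]

\begin{thm}[Homogenization]\label{thm:hom}
For each $H\in\cH_L$ there is a deterministic, coercive, $L$-Lipschitz function $\ol H$ such that, almost surely and for all admissible $f$, $u^\ep-\hat u^\ep\to0$ locally uniformly on $\R^n\times[0,\infty)$.
\end{thm}

Our main object is the error
\[
\cE(\ep;H,f):=\E\Big[\max_i\ \max_{|x|\le1,\ 0\le t\le1}|u_i^\ep(x,t)-\hat u_i^\ep(x,t)|\Big].
\]
Let $\BB(k)$ be Rad\'o's Busy Beaver function \cite{Ra}. It is the largest number of steps made by a Turing machine with $k$ states and two tape symbols which is started on a blank tape and eventually halts. For $0<\ep\le1$ put
\[
\beta(\ep):=\max\{k:\BB(k)\le1/\ep\}.
\]
Since $\BB$ eventually exceeds every computable function, $\beta(\ep)$ tends to infinity more slowly than any computable, nondecreasing, unbounded function of $1/\ep$.

\begin{thm}[Optimal Rate of Convergence]\label{thm:rate}\
\begin{itemize}
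\item[(i)] There are $\alpha>0$, depending only on $n,L$, and $C>0$, depending only on $n,L,(c_{ik})$, such that
\[
\cE(\ep;H,f)\le C\beta(\ep)^{-\alpha}
\]
for all $H\in\cH_L$, all admissible $f$ and all $0<\ep\le1$.
\item[(ii)] Let $n\ge2$ and let $L$ be larger than a constant depending on $n$. There are $H\in\cH_L$ and $c>0$ such that, for $f_i(x)=\sqrt{1+|x|^2}$ and all small $\ep$,
\[
\cE(\ep;H,f)\ge c\,\beta(\ep)^{-2}.
\]
\end{itemize}
\end{thm}

This identifies the rate up to the value of the exponent, which we do not determine. The slowness has a different origin from that in \cite{ACS}. Here the law is fixed, and (A2) excludes thin tails. Indeed, by (i) the convergence is not arbitrarily slow.

The next result shows that one finitely described equation can already have an uncomputable limit. A real number is \emph{left-computable} if it is the supremum of a computable sequence of rationals. Such a number need not be computable, as Chaitin's halting probability shows. We call a system \emph{computable} if an algorithm evaluates the $c_{ik}$, and the $H_i$ at rational arguments, to any required accuracy. We call $H$ \emph{semialgebraic} if, over $y\in[0,1]^n$, the graph of each $H_i$ is described by finitely many polynomial inequalities with integer coefficients.

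\begin{thm}[Minimum of the Effective Hamiltonian]\label{thm:min}
Let $n\ge2$.
\begin{itemize}
\item[(i)] If $H\in\cH_L$ and the system is computable, then $\min\ol H$ is left-computable.
\item[(ii)] For every left-computable $\mu_*$ there are $L$ and a semialgebraic $H\in\cH_L$ with $\ol H(0)=\min\ol H=\mu_*$.
\end{itemize}
\end{thm}

In both constructions $H_1=\dots=H_m$, so these phenomena are present for single equations. Our last theorem shows that they require $\ol H$ to be nearly flat somewhere. Set
\[
\Flat(p,\sig):=\min\{|q-p|:|\ol H(q)-\ol H(p)|\ge\sig\}.
\]

\begin{thm}[Rate in the Absence of Flat Parts]\label{thm:flat}
There are $C,\ep_0>0$, depending only on $n,L,(c_{ik})$, such that for all $H\in\cH_L$, all admissible $f$ and all $\ep<\ep_0$,
\[
\cE(\ep;H,f)\le C\sup_{|p|\le1}\Flat\big(p,C|\log\ep|^{-1/12}\big).
\]
\end{thm}

Several of our tools are borrowed. The concentration estimate combines the averaging device of Benjamini, Kalai and Schramm \cite{BKS} with an inequality of Falik and Samorodnitsky \cite{FaS} and Bena\"im and Rossignol \cite{BR}. See \cite{MaN,Ch} for related applications to convex equations and growth models. Proposition \ref{prop:scales} is a multiscale induction of the usual kind, with one bad cluster allowed per box. The coexistence of explicit crossing inequalities and uncomputable rates is known for ergodic averages \cite{Bi,AGT}. The encoding of computations by local rules comes from tiling theory \cite{Be}, and Theorem \ref{thm:min} is in the spirit of the characterization of entropies by Hochman and Meyerovitch \cite{HM}. For undecidability and Busy Beaver bounds in spin systems, see \cite{CPW,Sh}. The steps specific to Hamilton--Jacobi equations are the removal of a bad cluster by bending the initial plane, the resulting crossing inequality, and the barrier of Lemma \ref{lem:sub}.

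In Section \ref{sec:hom} we construct $\ol H$. Section \ref{sec:rate} treats the initial layer and proves Theorems \ref{thm:hom}, \ref{thm:rate}(i) and \ref{thm:flat}. Section \ref{sec:machine} proves Theorems \ref{thm:rate}(ii) and \ref{thm:min}. Two auxiliary lemmas are proved in the Appendix.

\medskip
\noindent{\bf Notations.}
$B(x,r)$ is the closed ball, $[p,q]$ is the segment from $p$ to $q$, and $\ell_p(y)=p\cdot y$. A scalar function is identified with the $m$-tuple all of whose entries equal it, and inequalities between tuples hold entrywise. In Sections \ref{sec:hom} and \ref{sec:rate}, the constants $C,c>0$ depend only on $n,L,(c_{ik})$ and the number $R$ fixed below.

\section{Construction of the Effective Hamiltonian}\label{sec:hom}

Fix $R\ge1$ and put $M:=L^2(R+3)$. We construct $\ol H$ on $B(0,R)$, using slopes in $B(0,M)$.

\subsection{Finite-time effective Hamiltonians}
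Let $S(t)$ be the solution operator of $({\rm C}_1)$. We refer to \cite{EL,IK} for existence and comparison. As for single equations, (A2) localizes the comparison principle to cones of slope $L$, because the coupling term has the favorable sign at a maximum over all components. Hence:
\begin{itemize}
\item if $a\in\R$ and $\phi\le\psi+a$ on $B(y,Lt)$, then $S(t)\phi(y)\le S(t)\psi(y)+a$;
\item changing the $H_i$ by at most $\del$ on $B(y,Lt)\times\R^n$ changes $S(t)\phi(y)$ by at most $\del t$.
\end{itemize}

\begin{lem}\label{lem:lip}
If $|p|\le M$ and $w=S(\cdot)\ell_p$, then $|Dw_i|+|w_i-w_k|\le C$ on $\R^n\times[0,\infty)$.
\end{lem}
\begin{proof}
Comparison with $\ell_p\pm Ct$, and then with time translates of $w$, gives $|(w_i)_t|\le C$. By (A1), $w$ is locally Lipschitz, so the equations hold almost everywhere. Multiplying them by $\lambda_i$ and adding removes the coupling and gives $\sum_i\lambda_iH_i(y,Dw_i,\om)\le C$. Hence $|Dw_i|\le C$, and then $|Aw|\le C$. The kernel of $A$ consists of the constant tuples, so $|w_i-w_k|\le C$.
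\end{proof}

For $t>0$ and integers $j\ge1$, define
\[
X_t^i(y,p):=\frac{p\cdot y-(S(t)\ell_p)_i(y)}{t},\qquad \ol H_j(p):=\E X^1_{2^j}(0,p).
\]
By comparison, $X^i_t(y,p)$ lies between the infimum and the supremum of the functions $H_k(\cdot,p,\om)$, so it obeys the bounds in (A1). For $p,p'\in B(0,M)$ we have
\begin{equation}\label{eq:Xlip}
|X_t^i(y,p)-X_t^k(y',p')|\le L|p-p'|+C\,\frac{1+|y-y'|}{t}.
\end{equation}
Each $\ol H_j$ is $L$-Lipschitz. Moreover, $X_t^i(y,p)$ depends only on the $\om_z$ with $|z-y|\le L(t+1)$, and it is $L$-Lipschitz in these variables for the maximum norm.

\begin{lem}\label{lem:iter}
Let $\psi$ be smooth and Lipschitz, with $|D^2\psi|\le b$, and let $T$ be an integer multiple of $t$. If $X_t^i(y,D\psi(y))\ge\mu$ for all $i$ and all $y\in B(x,LT)$, then
\[
S(T)\psi(x)\le\psi(x)-T(\mu-L^2bt).
\]
\end{lem}
\begin{proof}
On $B(y,Lt)$, the function $\psi$ exceeds its tangent plane at $y$ by at most $L^2bt^2$. Therefore $S(t)\psi\le\psi-t(\mu-L^2bt)$ on $B(x,LT)$. Iterate this inequality on the balls $B(x,LT-kLt)$.
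\end{proof}

\subsection{Concentration}
\begin{prop}\label{prop:conc}
Let $t=2^j$, $x\in\R^n$ and $0<\del<1$. Outside an event of probability at most
\[
\kappa(j,\del):=C\del^{-2n}e^{-c\del\sqrt j},
\]
we have $|X^i_t(y,p)-\ol H_j(p)|\le\del$ for all $i$, $y\in B(x,t)$ and $|p|\le M$.
\end{prop}
\begin{proof}
We may assume that $j$ is large and $\del\sqrt j\ge1$. Fix $p$, and let $Y$ be the average of $X^1_t(y,p)$ over $y\in\{1,\dots,\lceil\sqrt t\rceil\}^n$. Then $\E Y=\ol H_j(p)$ and $|Y-X^1_t(0,p)|\le Ct^{-1/2}$.

Write $\partial_z=\partial/\partial\om_z$. The Lipschitz bound in the maximum norm gives $\sum_z|\partial_zX_t^1(y,p)|\le L$ almost surely. By stationarity, $\E|\partial_zX_t^1(y,p)|=\E|\partial_{z-y}X_t^1(0,p)|$, so $\E|\partial_zY|\le Lt^{-1/2}$. Consequently
\begin{equation}\label{eq:infl}
\sum_z|\partial_zY|^2\le L^2,\qquad \sum_z(\E|\partial_zY|)^2\le L^2t^{-1/2}.
\end{equation}

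Let $a_0$ be a median of $Y$, let $a\ge a_0$, and put $P_a=\bP(Y>a)$. Let $h=Kj^{-1/2}$ with $K\ge1$, and set $g=\min\{(Y-a)_+,h\}$. Then $g=0$ with probability at least $1/2$, and $g=h$ with probability at least $P_{a+h}$. Hence $\Var g\ge h^2P_{a+h}/2$. If $P_{a+h}\ge t^{-1/4}$, then Lemma \ref{lem:FS} and \eqref{eq:infl} give
\[
\frac{h^2P_{a+h}}2\,\log\frac{h^2t^{1/4}}{2L^2}\le C_0L^2P_a .
\]
The logarithm is at least $j/10$ for large $j$. Taking $K$ to be a large constant, we find in all cases that $P_{a+h}\le\max\{P_a/2,t^{-1/4}\}$. Thus
\[
\bP(Y>a_0+kh)\le\max\{2^{-k},t^{-1/4}\}.
\]
The same argument applies to the lower tail. Since $|Y|\le C$, only $k\le C\sqrt j$ matters, and we obtain $\bP(|Y-a_0|>s)\le Ce^{-cs\sqrt j}$ for all $s>0$. In particular $|a_0-\E Y|\le Cj^{-1/2}$, and so
\[
\bP\big(|X^1_t(0,p)-\ol H_j(p)|>\del/2\big)\le Ce^{-c\del\sqrt j}.
\]
We conclude by \eqref{eq:Xlip}, stationarity and a union bound over a $c\del t$-net of lattice points and a $c\del$-net of slopes.
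\end{proof}

\subsection{Comparison of different scales}
The next proposition says that $\ol H_j(p)$ cannot move to a new level unless the values at nearby slopes also visit that level. Its error does not depend on the distance between the two scales.

\begin{prop}\label{prop:scales}
Let $0<\del<1$, $C\del^{-3}\le j<j'$ and $p,q\in B(0,M)$. Then
\begin{align}
\ol H_{j'}(p)&\ge\min\Big\{\min_{[p,q]}\ol H_j,\ \min_{j\le l<j'}\ol H_l(q)\Big\}-\del,\label{eq:low}\\
\ol H_{j'}(p)&\le\max\Big\{\max_{[p,q]}\ol H_j,\ \max_{j\le l<j'}\ol H_l(q)\Big\}+\del.\label{eq:up}
\end{align}
In particular, $|\ol H_{j+1}-\ol H_j|\le\del$ on $B(0,M)$.
\end{prop}
\begin{proof}
We prove \eqref{eq:low} with $C\del$ in place of $\del$. The proof of \eqref{eq:up} is the same with the inequalities reversed, and the last assertion is the case $q=p$, $j'=j+1$.

Let $\mu$ be the minimum in \eqref{eq:low}. Put $K=\lceil K_0/\del\rceil$, where $K_0$ is a large constant, and let $\Lam_k$ be the power of $2$ in $[(K+k)^4,2(K+k)^4)$. Define
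\[
t_0=2^j,\quad t_{k+1}=\Lam_kt_k,\qquad \mu_0=\mu-\del,\quad\mu_{k+1}=\mu_k-C_1\Lam_k^{-1/2},
\]
with $C_1$ to be fixed below. Then $\mu_k\ge\mu-C\del$ for all $k$. If the constant in $j\ge C\del^{-3}$ is large, then $K\le j$ and $\del\sqrt{j+k}\ge(j+k)^{1/6}$. Since $\log_2t_k\ge j+k$, it follows that
\begin{equation}\label{eq:kappa}
\kappa(\log_2t_k,\del)\le\Lam_k^{-6n}\quad\text{for all }k\ge0 .
\end{equation}

Call $y$ \emph{$k$-bad} if $X^i_{t_k}(y,p')<\mu_k$ for some $i$ and some $p'\in[p,q]$. Let $P_k$ be the supremum over $x$ of the probability that $B(x,t_k)$ contains a $k$-bad point.

\smallskip
{\bf Claim.} $P_k\le\Lam_k^{-3n}$ whenever $t_k\le2^{j'}$.
\smallskip

For $k=0$ this follows from Proposition \ref{prop:conc} and \eqref{eq:kappa}. Assume it for $k$, and let $t_{k+1}\le2^{j'}$. Cover $B':=B(x,(L+1)t_{k+1})$ by $C\Lam_k^n$ balls of radius $t_k$. If the centers of two of them are more than $6Lt_k$ apart, the events that they contain $k$-bad points are independent. Also, $\ol H_l(q)\ge\mu$ for $l=\log_2t_k$. Hence, outside an event of probability at most
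\[
C\Lam_k^{2n}P_k^2+C\Lam_k^n\kappa(\log_2t_k,\del)\le C\Lam_k^{-4n}\le\Lam_{k+1}^{-3n},
\]
the following two statements hold:
\begin{itemize}
\item[(a)] all $k$-bad points of $B'$ lie in one ball $B(y_0,8Lt_k)$;
\item[(b)] $X^i_{t_k}(y,q)\ge\mu_k$ for all $i$ and all $y\in B'$.
\end{itemize}

We show that (a) and (b) exclude $(k+1)$-bad points in $B(x,t_{k+1})$. Fix a smooth $\chi:\R\to\R$ with $0\le\chi'\le1$, $\chi'=1$ on $[-1,1]$ and $\chi'=0$ outside $[-2,2]$. Given $p'\in[p,q]$, write $q-p'=|q-p'|e$ with $|e|=1$, and set
\[
W=t_k\Lam_k^{1/2}\ge8Lt_k,\qquad
\psi(y)=p'\cdot y+|q-p'|\,W\chi\Big(\frac{e\cdot(y-y_0)}W\Big).
\]
The gradient of $\psi$ lies in $[p,q]$ everywhere, and it equals $q$ at every $k$-bad point of $B'$. Therefore $X^i_{t_k}(y,D\psi(y))\ge\mu_k$ on all of $B'$. Since $|D^2\psi|\le C/W$ and $|\psi-\ell_{p'}|\le CW$, Lemma \ref{lem:iter} gives, for $y\in B(x,t_{k+1})$,
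\[
X^i_{t_{k+1}}(y,p')\ge\mu_k-\frac{Ct_k}W-\frac{CW}{t_{k+1}}=\mu_k-2C\Lam_k^{-1/2}.
\]
With $C_1=2C$, this proves the claim.

Finally, choose $k$ with $t_k\le2^{j'}<t_{k+1}$. Outside an event of probability $C\Lam_k^nP_k\le C\del$, there is no $k$-bad point in $B(0,2^{j'}L)$. In that case Lemma \ref{lem:iter}, with $\psi=\ell_p$, gives $X^1_{2^{j'}}(0,p)\ge\mu_k$. Taking expectations, we get $\ol H_{j'}(p)\ge\mu-C\del$.
\end{proof}

\subsection{A crossing inequality}
We say that a sequence \emph{crosses $[a,b]$ $N$ times} if there are indices $l_0<\dots<l_N$ at which it is alternately $\le a$ and $\ge b$, starting with either.

\begin{prop}\label{prop:cross}
Let $|p|\le R$ and $0<\gam=b-a<1$. The sequence $(\ol H_l(p))_{l\ge C\gam^{-6}}$ crosses $[a,b]$ at most $\lceil4LM/\gam\rceil$ times.
\end{prop}
\begin{proof}
Put $N_0=\lceil4LM/\gam\rceil$ and $\del=\gam/(8N_0)$. Proposition \ref{prop:scales} applies with this $\del$ to all the indices considered.

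Suppose that $(\ol H_l(p'))$ crosses $[a',b']$ $N\ge1$ times, at indices $l_0<\dots<l_N$, where $b'-a'\ge\gam/2$. Let $p',q\in B(0,M)$ satisfy $|q-p'|\le\gam/(4L)$. If the passage from $l_s$ to $l_{s+1}$ is upward, then
\[
\max_{[p',q]}\ol H_{l_s}\le a'+\gam/4<b'-\del .
\]
By \eqref{eq:up}, $\ol H_l(q)\ge b'-\del$ for some $l\in[l_s,l_{s+1})$. For a downward passage, \eqref{eq:low} gives an index in the same range with $\ol H_l(q)\le a'+\del$. Thus $(\ol H_l(q))$ crosses $[a'+\del,b'-\del]$ $N-1$ times.

In $N_0$ such steps we can move from $p$ to a point $q$ with $|q|=M$. If there were more than $N_0$ crossings at $p$, one would remain at $q$. Then $\ol H_l(q)\le b\le L(R+1)$ for some $l$, whereas (A1) gives $\ol H_l(q)\ge L(R+2)$.
\end{proof}

Since $R$ is arbitrary, it follows that
\[
\ol H:=\lim_{j\to\infty}\ol H_j
\]
exists locally uniformly on $\R^n$. It is $L$-Lipschitz and obeys the bounds in (A1).

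\begin{cor}\label{cor:jumps}
Let $0<\gam<1$ and $P\subset B(0,R)$. Suppose that $C\gam^{-6}\le l_0<\dots<l_N$ and that $\sup_P|\ol H_{l_{s+1}}-\ol H_{l_s}|\ge\gam$ for each $s<N$. Then $N\le C\gam^{-n-2}$. If $P$ is a segment, then $N\le C\gam^{-3}$.
\end{cor}
\begin{proof}
Take a $\gam/(4L)$-net of $P$. For each $s$, the value at some point of the net changes by at least $\gam/2$. It therefore passes over one of $C/\gam$ intervals $[k\gam/4,(k+1)\gam/4]$. By Proposition \ref{prop:cross}, each pair of a point and an interval occurs at most $C/\gam$ times.
\end{proof}

\section{Initial Layers and Upper Bounds for the Error}\label{sec:rate}

\subsection{Convergence to matched solutions}
We pass from linear to general data by combining the barrier functions of \cite{MT} with the standard argument for monotone schemes \cite{CL}.

\begin{prop}\label{prop:cauchy}
Let $0<\gam<1$, and let $j\ge1$ satisfy $\gam^2/2<2^j\ep\le\gam^2$. Put
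\[
\Delta_j:=\max\big\{|X^i_{2^j}(y,p)-\ol H(p)|:\ 1\le i\le m,\ |y|\le(L+1)2^{j+1}\gam^{-2},\ |p|\le1\big\}.
\]
For all admissible $f$, we have $|u^\ep_i-\hat u^\ep_i|\le C(\gam+\Delta_j)$ on $B(0,1)\times[0,1]$. If $j\ge C\gam^{-3}$, then
\begin{equation}\label{eq:E}
\cE(\ep;H,f)\le C\Big(\gam+\max_{B(0,1)}|\ol H_j-\ol H|\Big).
\end{equation}
\end{prop}
\begin{proof}
Let $g=e^{-tA/\ep}f$. The matrix $e^{-tA/\ep}$ is stochastic, so each $g_i$ is $1$-Lipschitz in $x$. Hence $g+2Lt$ is a supersolution and $g-2Lt$ is a subsolution of $({\rm C}_\ep)$, and $|u_i^\ep-g_i|\le2Lt$. Similarly $|u-\ol f|\le2Lt$. Thus $|u_i^\ep-\hat u_i^\ep|\le4Lt$, which settles the case $t\le\gam$.

For $t\ge\gam$, irreducibility gives $|g_i-\ol f|\le Ce^{-c\gam/\ep}\le C\gam$. So $|\hat u_i^\ep-u|\le C\gam$ for these $t$. Also, $u^\ep$ is within $C\gam$ of the solution of $({\rm C}_\ep)$ with datum $\ol f$ at time $\gam$, and hence at all later times. We may therefore assume that $f_i=\ol f$ for all $i$.

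Extend $u$ by $\ol f+2Lt$ for $t<0$. The extension is a Lipschitz supersolution of the equation in \eqref{eq:limit} on $\R^{n+1}$: at a point with $t\le0$, any subgradient $(p,a)$ has $|p|\le1$ and $a\ge2L$. Let
\[
u_\gam(x,t)=\min_{(y,s)}\Big\{u(y,s)+\frac{|x-y|^2+|t-s|^2}{2\gam}\Big\},
\]
so that $|u_\gam-u|\le C\gam$. Fix $(x,t)$ and a minimizer $(y,s)$. Then $(p,a)=(x-y,t-s)/\gam$ is a subgradient of $u$, and so $|p|\le1$ and $a+\ol H(p)\ge0$. With $h=2^j\ep$, we have
\[
u_\gam(x',t-h)\le u_\gam(x,t)+p\cdot(x'-x)-ah+Ch^2/\gam\quad\text{for }|x'-x|\le Lh.
\]
Let $S^\ep$ be the solution operator of $({\rm C}_\ep)$. For $|x|\le L+1$ we deduce that
\begin{align*}
\big(S^\ep(h)u_\gam(\cdot,t-h)\big)_i(x)&\le u_\gam(x,t)-h\big(a+X^i_{2^j}(x/\ep,p)\big)+Ch\gam\\
&\le u_\gam(x,t)+h(\Delta_j+C\gam).
\end{align*}
Iterating on shrinking balls gives $u_i^\ep\le u+\Delta_j+C\gam$ on $B(0,1)$ at the times $kh\le1$. Both functions are $2L$-Lipschitz in $t$, which covers the other times. The lower bound is symmetric.

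Finally, by Proposition \ref{prop:conc},
\begin{equation}\label{eq:Delta}
\bP\Big(\Delta_j>\gam+\max_{B(0,1)}|\ol H_j-\ol H|\Big)\le C\gam^{-2n}\kappa(j,\gam).
\end{equation}
This is at most $\gam$ when $j\ge C\gam^{-3}$. Since $\Delta_j\le C$, we obtain \eqref{eq:E}.
\end{proof}

\begin{proof}[Proof of Theorem {\rm\ref{thm:hom}}]
For fixed $\gam$, the right side of \eqref{eq:Delta} is summable in $j$, so $\limsup_j\Delta_j\le\gam$ almost surely. Letting $\gam\to0$ along a sequence gives almost sure convergence on $B(0,1)\times[0,1]$, uniformly in admissible $f$. For $T\ge1$, the function $T^{-1}u^\ep(Tx,Tt)$ solves $({\rm C}_{\ep/T})$ with admissible data. This gives convergence on every bounded set.
\end{proof}

\subsection{The Busy Beaver bound}
Corollary \ref{cor:jumps} bounds the number of jumps of $(\ol H_j)$, but not their positions. However, a Turing machine which is told the number of jumps can find the last one.

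Take $R=1$, and let the integer $K$ be larger than the constant in Lemma \ref{lem:lip}. For an integer $\nu\ge2$, a \emph{$\nu$-table} of the system lists approximations, by multiples of $1/\nu$ and with error at most $1/\nu$, of the following numbers:
\begin{itemize}
\item the $c_{ik}$, whose approximations are taken nonnegative;
\item the values $H_i(y,p,\om)$ at points with coordinates in $\nu^{-1}\Z$, $y\in[0,1)^n$ and $|p|\le K$.
\end{itemize}
It has at most $C\nu^D$ entries, where $D=2n+\#\{z\in\Z^n:|z|\le L+\sqrt n\}$. By Lemma \ref{lem:alg}, a fixed algorithm computes from a $\nu$-table, an integer $j$ and a rational $p\in B(0,M)$ a rational number $h_j(p)$ such that
\begin{equation}\label{eq:alg}
|h_j(p)-\ol H_j(p)|\le C_2/\nu .
\end{equation}
We take $C_2$ to be a positive integer.

\begin{proof}[Proof of Theorem {\rm\ref{thm:rate}(i)}]
Let $\nu\ge2$, $\gam=1/\nu$ and $P=\nu^{-1}\Z^n\cap B(0,1)$, and fix a $\nu$-table. Put $l_0=\lceil C\nu^6\rceil$. Given $l_s$, let $l_{s+1}$ be the first $l>l_s$, if there is one, with $\max_P|h_l-h_{l_s}|\ge3C_2\gam$. By \eqref{eq:alg} and Corollary \ref{cor:jumps}, this sequence has a last term $l_N$, and $N\le C\nu^{n+2}$. For $l\ge l_N$ we have $|\ol H_l-\ol H_{l_N}|\le5C_2\gam$ on $P$. Hence
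\begin{equation}\label{eq:last}
\max_{B(0,1)}|\ol H_j-\ol H|\le C\gam\quad\text{for all }j\ge l_N .
\end{equation}

Consider a Turing machine which starts on a blank tape and does the following. First it writes $\nu$, $l_0$, $N$ and the table, using a bounded number of states per bit. Then it runs a fixed program which finds $l_1,\dots,l_N$ in turn, counts up to $\nu^22^{l_N}$, and halts. This machine has at most $C_3\nu^{D+1}$ states, for some integer $C_3$. Therefore
\[
\nu^22^{l_N}\le\BB(C_3\nu^{D+1}).
\]

Now let $\nu$ be the largest integer with $C_3\nu^{D+1}\le\beta(\ep)$. We may assume that $\nu\ge2$, because $\cE\le4L$ always. Then $2^{l_N}\ep\le\gam^2$, so the integer $j$ of Proposition \ref{prop:cauchy} is at least $l_N$. By \eqref{eq:E} and \eqref{eq:last},
\[
\cE(\ep;H,f)\le C/\nu\le C\beta(\ep)^{-1/(D+1)}.\qedhere
\]
\end{proof}

\subsection{The rate in the absence of flat parts}
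\begin{prop}\label{prop:flat}
If $|p|\le1$, $0<\sig<1$ and $j\ge C\sig^{-12}$, then
\[
|\ol H_j(p)-\ol H(p)|\le2L\Flat(p,\sig).
\]
\end{prop}
\begin{proof}
Choose $q$ with $|q-p|=\Flat(p,\sig)$ and $|\ol H(q)-\ol H(p)|=\sig$. By (A1), $|q|\le4L^2$, and we take $R=4L^2$. Let $\del=c\sig^4$.

Put $l_0=j$. As long as possible, let $l_{s+1}$ be the first $l>l_s$ with $\max_{[p,q]}|\ol H_l-\ol H_{l_s}|\ge\sig/4$. Then append one last index $l_N$, so large that $|\ol H_{l_N}-\ol H|\le\del$ on $[p,q]$. By Corollary \ref{cor:jumps}, $N\le C\sig^{-3}$, and we choose $c$ so that $(N+1)\del<\sig/4$. By the last assertion of Proposition \ref{prop:scales},
\begin{equation}\label{eq:block}
|\ol H_l-\ol H_{l_{s+1}}|\le\sig/2+\del\quad\text{on }[p,q],\quad\text{for }l_s\le l<l_{s+1}.
\end{equation}

Let $[a_s,b_s]$ be the range of $\ol H_{l_s}$ on $[p,q]$. Call $s$ exceptional if $b_{s+1}>b_s+\del$ or $a_{s+1}<a_s-\del$. In the first case, apply \eqref{eq:up} to a maximum point of $\ol H_{l_{s+1}}$ on the segment and to any $q'\in[p,q]$. We get $\ol H_l(q')\ge b_{s+1}-\del$ for some $l\in[l_s,l_{s+1})$. By \eqref{eq:block}, $b_{s+1}-a_{s+1}\le\sig/2+2\del$. The second case leads to the same bound.

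If there were an exceptional $s$, then starting from the last one we would get $b_N-a_N\le\sig/2+2N\del$. This contradicts $b_N-a_N\ge\sig-2\del$. So no $s$ is exceptional, and $\ol H(p)\in[a_0-\sig,b_0+\sig]$. Hence
\[
|\ol H_j(p)-\ol H(p)|\le L|q-p|+\sig\le2L|q-p|.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem {\rm\ref{thm:flat}}]
Take $\gam=\sig=C'|\log\ep|^{-1/12}$ with $C'$ large. For small $\ep$, the integer $j$ of Proposition \ref{prop:cauchy} satisfies $j\ge|\log\ep|\ge C\sig^{-12}$. Combine \eqref{eq:E} with Proposition \ref{prop:flat}, and use $\sig\le L\Flat(p,\sig)$.
\end{proof}

\section{Flat Parts Produced by Turing Machines}\label{sec:machine}
In this section $n\ge2$, $r:=\sqrt n$ and $\eta:=1/60$. The constants $C$ depend only on $n$. Points of $\Z^n$ are called sites. We take all the $H_i$ equal and all the $f_i$ equal, so that $({\rm C}_\ep)$ reduces to a single equation.

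\subsection{The Hamiltonian associated with a machine}
Let $\sM$ be a Turing machine with one two-sided tape, whose initial state is not the halting state. Its head moves by at most one cell per step, and nothing changes after it halts. The \emph{content} of a cell is its tape symbol, together with the state if the head is there. The content of a cell at the next time is a function $\Phi$ of the present contents of that cell and its two neighbors. We extend $\Phi$ arbitrarily to triples with several heads.

An \emph{initial tape} is a word
\[
\cdots\triangleleft\ \triangleleft\ \bullet\ b_1\cdots b_k\ \triangleright\ \triangleright\cdots,\qquad k\ge0,\quad b_l\in\{0,1\}.
\]
Here $\triangleleft$ and $\triangleright$ both stand for a blank cell, $\bullet$ is a blank cell carrying the head in its initial state, and the $b_l$ are called digits. We use two kinds of machines. For a machine \emph{without input}, only $k=0$ is allowed. A machine \emph{with input} must visit all the digits and the following blank before it halts.

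\medskip
\noindent{\it Symbols.}
Fix a finite set $\Theta$ of rational unit vectors which is $\eta/2$-dense in the sphere. The alphabet $\Sigma$ consists of a void symbol and of all pairs $(\theta,\text{label})$ with $\theta\in\Theta\cup\{*\}$. There are four kinds of labels, and we name a site after the kind it carries:
\begin{itemize}
\item an \emph{empty} label;
\item an \emph{initial} label, which is a letter of an initial tape;
\item a \emph{computed} label, which is a cell content;
\item a \emph{pointer}, which is a vector $\xi\in\Z^n$ with $0<|\xi|\le9r$.
\end{itemize}
Consider a configuration $a:\Z^n\to\Sigma$, and write $\theta_z$ for the first entry of $a(z)$. The \emph{parents} of a computed site $z$ are $z-e_2-e_1$, $z-e_2$ and $z-e_2+e_1$. The parent of a site $z$ with pointer $\xi$ is $z+\xi$. Other sites have no parents. The \emph{rules at $z$} are as follows.
\begin{itemize}
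\item[(R1)] $a(z)$ is not void.
\item[(R2)] If $z$ has parents, then $\theta_{z'}\in\Theta$ and $|\theta_{z'}-\theta_z|\le3\eta$ for all $|z'-z|\le11r$. Moreover, each parent $z+\xi$ satisfies $\xi\cdot\theta_z\le-|\xi|/10$.
\item[(R3)] If $z$ is a pointer, then its parent is a pointer or a computed site containing the halting state.
\item[(R4)] If $z$ is computed, then its parents are either all computed, or all initial and spell a subword of an initial tape. Moreover, the content of $z$ is obtained from theirs by $\Phi$.
\end{itemize}

A \emph{halting triangle} of height $N\ge1$ is a set $\{z-ke_2+le_1:0\le k\le N,\ |l|\le k\}$ with three properties. Its bottom row is initial and spells a subword of an initial tape. Its other sites are computed, with contents given by $\Phi$. Its top $z$ contains the halting state.

Such a triangle is a piece of the space-time diagram of a run of $\sM$ which halts within $N$ steps. It contains the whole trajectory of the head up to time $N$, so its bottom row contains the whole input.

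\medskip
\noindent{\it Reading the medium.}
Divide $[0,1/2)$ into equal half-open intervals, one for each nonvoid symbol, and assign $[1/2,1]$ to the void symbol. In this way $\om$ determines a configuration $a$. Choose piecewise affine functions $\phi,s:[0,1]\to[0,1]$, with rational coefficients and Lipschitz constants at most $C|\Sigma|$, such that:
\begin{itemize}
\item $\phi$ vanishes on $[1/2,1]$ and at all endpoints of the intervals;
\item $\phi=1$ on the middle third of each nonvoid interval;
\item $s$ maps each of these middle thirds onto $[0,1]$.
\end{itemize}
Define the \emph{score} $Q_z(\om)$ to be $0$ if a rule fails at $z$. Otherwise let it be the smallest of the numbers $\phi(\om_{z'})$ with $|z'-z|\le11r$ and, if $z$ is an initial site with digit $b$, of the number
\begin{equation}\label{eq:digit}
\big(b+s(\om_{z+e_1})-s(\om_z)\big)_+ .
\end{equation}
The score vanishes wherever one of the symbols involved changes. Hence it is $C|\Sigma|$-Lipschitz in $\om$. The term \eqref{eq:digit} is used only for Theorem \ref{thm:min}.

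\medskip
\noindent{\it The Hamiltonian.}
Choose semialgebraic $C$-Lipschitz functions $\zeta,\psi_a:\R^n\to[0,1]$, for $a\in\Sigma$, as follows. We take $\zeta(y)=1$ for $|y|\le r/2$ and $\zeta(y)=0$ for $|y|\ge r$. If $a$ is void, then $\psi_a=0$. Otherwise let $\theta$ be the first entry of $a$.
\begin{itemize}
\item If $\theta=*$, then $\psi_a(p)=1$ for $|p|\le1$, and $\psi_a(p)=0$ for $|p|\ge2$.
\item If $\theta\in\Theta$ and $a$ is not a pointer, then $\psi_a(p)=1$ when $|p|=1$ and $|p-\theta|\le\eta$. It vanishes unless $0<|p|<2$ and $\big|p/|p|-\theta\big|<2\eta$.
\item If $\theta\in\Theta$ and $a$ is a pointer, then $\psi_a(p)=1$ when $1\le|p|\le4$ and $\big|p/|p|-\theta\big|\le\eta$. It vanishes unless $0<|p|<5$ and $\big|p/|p|-\theta\big|<2\eta$.
\end{itemize}
Set
\[
G_\sM(y,p,\om):=\max_{z\in\Z^n}\min\Big\{\zeta(y-z),\ \psi_{a(z)}(p),\ \min_{|z'-z|\le2r}Q_{z'}(\om)\Big\}.
\]
This function is stationary and semialgebraic, takes values in $[0,1]$, and vanishes for $|p|\ge5$. It depends only on the $\om_z$ with $|z-y|\le14r$. It is $C$-Lipschitz in $(y,p)$ and $C|\Sigma|$-Lipschitz in $\om$.

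\subsection{Barrier functions}
The first lemma holds for every configuration, whatever errors it contains.

\begin{lem}[Subsolutions]\label{lem:sub}
Fix $\om$ and $\mu\ge0$. Suppose that $F:=\{z:Q_z(\om)\le\mu\}$ is nonempty and meets every halting triangle. Then there is a $2$-Lipschitz function $v$ such that
\[
-2\dist(\cdot,F)\le v\le0\qquad\text{and}\qquad G_\sM(y,Dv,\om)\le\mu\quad\text{in }\R^n .
\]
\end{lem}
\begin{proof}
The rules hold at every site outside $F$. Let $U\supset F$ be the set of sites from which some chain of successive parents either reaches $F$ or continues forever. Each $z\in U\setminus F$ has a parent $z+\xi_z\in U$.

We claim that every pointer belongs to $U$. Otherwise there is a pointer such that neither it nor any of its ancestors lies in $F$, and all its chains of parents are finite. By (R3), one of its ancestors is a computed site containing the halting state. Consider the rows of ancestors below that site. Neighboring triples of parents overlap, so by (R4) the row below a computed row is entirely computed or entirely initial. As chains are finite, some row is initial. All its consecutive triples are subwords of initial tapes, and hence so is the whole row. We have found a halting triangle disjoint from $F$, a contradiction.

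Let $Z$ be the closed $r$-neighborhood of
\[
F\cup\bigcup_{z\in U\setminus F}[z,z+\xi_z],
\]
and put $v=-2\dist(\cdot,Z)$. The bounds on $v$ are clear. Suppose that $p\in D^+v(y)$ and $G_\sM(y,p,\om)>\mu$. Then there is a site $z'$ with
\[
|y-z'|<r,\qquad\dist(z',F)>2r,\qquad\psi_{a(z')}(p)>0 .
\]

Assume first that $y\notin Z$. Then $v$ increases at rate $2$ in the direction of a nearest point of $Z$, so $|p|=2$. Thus $z'$ is a pointer. By the claim $z'\in U$, and so $y\in Z$, a contradiction.

Assume now that $y\in Z$. We have $\dist(y,F)>r$, and the end of each segment either lies in $F$ or starts another segment. So $y$ is within distance $r$ of a point of a half-open segment $[z,z+\xi_z)$ with $z\in U\setminus F$. Then $v(y+t\xi_z)=0$ for small $t\ge0$, which gives $p\cdot\xi_z\ge0$. On the other hand, $|z'-z|\le11r$. By (R2) and the choice of $\psi_{a(z')}$, we have $p\ne0$ and $\big|p/|p|-\theta_z\big|<5\eta$. Therefore
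\[
p\cdot\xi_z\le|p||\xi_z|\Big(-\frac1{10}+\frac1{12}\Big)<0,
\]
again a contradiction.
\end{proof}

\begin{lem}[Supersolutions]\label{lem:super}
Let $0<\mu\le1$, and suppose that $\sM$ halts on the input $b_1\cdots b_k$. If $k\ge1$, suppose also that there are $s_1,\dots,s_{k+1}\in[0,1]$ with $b_l+s_{l+1}-s_l>\mu$ for $1\le l\le k$. Then almost surely there is a convex $4$-Lipschitz function $V$ such that $V(y)-4|y|$ is bounded and
\[
|p|=4\quad\text{or}\quad G_\sM(y,p,\om)\ge\mu\qquad\text{for all }y\in\R^n,\ p\in\partial V(y).
\]
\end{lem}
\begin{proof}
We first build a configuration which obeys the rules at every site. Choose $R_1$ so large that $\big|y/|y|-z/|z|\big|\le\eta/2$ whenever $|z|\ge R_1$ and $|y-z|\le11r$. Put $\theta_z=*$ for $|z|<R_1$. At all other sites choose $\theta_z\in\Theta$ within $\eta/2$ of $z/|z|$.

Record the given run in a halting triangle with top $z_*=Te_2$. If the integer $T$ is large, all sites of the triangle satisfy $R_1+11r\le|z|\le T$ and $|\theta_z-e_2|\le\eta$. Thus the rules hold there.

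Call a lattice step from $z$ to $z+\xi$ \emph{inward} if $|\xi|\le9r$ and $|z+\xi|\le|z|-r$. Consider the sites $z\ne z_*$ from which $z_*$ can be reached by inward steps. Make each of them a pointer, pointing along the first step of such a path. These sites have $|z|>T$, so they lie outside the triangle. For an inward step, convexity of the norm gives
\[
\xi\cdot z/|z|\le|z+\xi|-|z|\le-|\xi|/9 .
\]
Since $1/9-\eta/2>1/10$, the rules hold at the pointers. All remaining sites get the empty label.

We claim that every site with $|z|\ge R_2:=e^\pi(T+4r)$ is a pointer. In a plane through $0$, $z$ and $e_2$, follow the logarithmic spiral from $z$ which makes the angle $\pi/4$ with the inward radial direction. After turning by at most $\pi$, it meets the positive $e_2$-axis at height at least $T+4r$. Continue down the axis to $z_*$. Along this curve the norm decreases at rate at least $1/\sqrt2$ per unit length. Cut the curve into arcs of length between $4r$ and $8r$, and move each division point to a nearest site, at distance at most $r/2$. The resulting steps have length at most $9r$ and decrease the norm by at least $4r/\sqrt2-r\ge r$. This proves the claim.

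Put $R_3=R_2+r$. Consider the event that, for all $|z|\le R_3+14r$, the variable $\om_z$ lies in the middle third of the interval of the prescribed symbol, and that \eqref{eq:digit} exceeds $\mu$ at each of the $k$ digits. By the hypothesis on the $s_l$, this event has positive probability. By independence, almost surely one of its lattice translates occurs. After translating, we may assume that it is the event itself. Then $Q_z\ge\mu$ for $|z|\le R_3+3r$. Set
\[
V(y)=\max\{|y|,\ 4|y|-3R_3\}.
\]

If $|y|>R_3$, then $|DV(y)|=4$. Otherwise let $z$ be a site nearest to $y$, so that $\zeta(y-z)=1$. It remains to check that $\psi_{a(z)}=1$ on $\partial V(y)$.
\begin{itemize}
\item If $\theta_z=*$, then $\partial V(y)\subset B(0,1)$.
\item If $\theta_z\in\Theta$ and $|y|<R_3$, then $\partial V(y)=\{y/|y|\}$, and $y/|y|$ is within $\eta$ of $\theta_z$.
\item If $|y|=R_3$, then $z$ is a pointer and $\partial V(y)=\{ty/|y|:1\le t\le4\}$, with $y/|y|$ again within $\eta$ of $\theta_z$.
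\end{itemize}
In each case the conclusion follows from the choice of $\psi_{a(z)}$.
\end{proof}

\subsection{The lower bound for the rate}
\begin{proof}[Proof of Theorem {\rm\ref{thm:rate}(ii)}]
For $k\ge1$, let $\sM_k$ be a machine without input which has $2^k$ states and two tape symbols, and halts after exactly $\BB(2^k)$ steps. Its alphabet $\Sigma$ has at most $C2^k$ symbols. Put
\[
p_k=2^{-k}e_1,\qquad\rho_k=2^{-k}/20,\qquad
G_k(y,p,\om)=\max\big\{G_{\sM_k}(y,p,\om),\ 1-\big||p|-4\big|\big\},
\]
and define
\[
H_i(y,p,\om):=(|p|-1)_++\sum_{k\ge1}\rho_k\,G_k\Big(y,\frac{p-p_k}{\rho_k},\om\Big).
\]
The $k$-th term is supported in $p\in B(p_k,5\rho_k)$, and these balls are disjoint subsets of $B(0,1)$. Since $\rho_k2^k=1/20$, each term is $C$-Lipschitz in all its variables. So $H\in\cH_L$ for $L\ge C$.

We first show that
\begin{equation}\label{eq:plateau}
\ol H=\rho_k\quad\text{on }B(p_k,4\rho_k).
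\end{equation}
On this ball $H_i\le\rho_k$, so $\ol H\le\rho_k$. For the converse, take $V$ from Lemma \ref{lem:super}, applied to $\sM_k$ with $\mu=1$. Then $\ell_{p_k}+\rho_kV-\rho_kt$ is a supersolution of the equation in $({\rm C}_1)$. For $p\in B(p_k,4\rho_k)$, it lies above $\ell_p$ at $t=0$, up to a random constant. Hence $\liminf_{t\to\infty}X^1_t(0,p)\ge\rho_k$ almost surely, and Fatou's lemma gives \eqref{eq:plateau}.

Given a small $\ep$, choose $k$ with $\beta(\ep)<2^k\le2\beta(\ep)$. Then $N:=\BB(2^k)>1/\ep$. Write $f(x)=\sqrt{1+|x|^2}$. Let $x_k\in B(0,1)$ satisfy $Df(x_k)=p_k$, and put $\tau=4\rho_k/L$. As $|D^2f|\le1$, we have $Df\in B(p_k,4\rho_k)$ on $B(x_k,L\tau)$. By \eqref{eq:plateau} and the finite speed of propagation,
\begin{equation}\label{eq:uk}
u(x_k,\tau)=f(x_k)-\rho_k\tau .
\end{equation}

The value $u^\ep_i(x_k,\tau)$ depends only on the $\om_z$ with $|z-x_k/\ep|\le4\rho_k/\ep+L$. This radius is less than $N/3$ for small $\ep$. We may therefore replace all the other $\om_z$ by $1$, which makes their symbols void. The modified medium has no halting triangle of $\sM_k$, since such a triangle has height at least $N$.

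Let $v$ be given by Lemma \ref{lem:sub} for the modified medium, with $\mu=0$. As $|Dv|\le2$, the function $\ell_{p_k}+\rho_kv$ is a time-independent subsolution, and it lies below $\ell_{p_k}$. Since $f$ lies above its tangent plane at $x_k$, comparison gives
\[
u_i^\ep(x_k,\tau)\ge f(x_k)+\ep\rho_kv(x_k/\ep)\ge f(x_k)-2\ep\rho_k\dist\big(x_k/\ep,\{z:\om_z\ge1/2\}\big).
\]
Here the last distance may be taken in the original medium, and its expectation is at most $C$. Together with \eqref{eq:uk}, this yields
\[
\cE(\ep;H,f)\ge\rho_k\big(4\rho_k/L-C\ep\big).
\]
Since $\rho_k\ge1/(40\beta(\ep))$ and $\ep\beta(\ep)\to0$, the proof is complete.
\end{proof}

\subsection{The minimum of the effective Hamiltonian}
\begin{proof}[Proof of Theorem {\rm\ref{thm:min}}]
(i) Take $R=1$. By (A1), $\ol H_l(0)\le L$, while $\ol H_l(q)\ge3L$ for $|q|\ge M$. Thus all the minima are attained in $B(0,M)$. Applying \eqref{eq:low} with $|q|=M$ and letting $j'\to\infty$, we get $\min\ol H\ge\min\ol H_j-C_4j^{-1/3}$ for all $j$, with some integer $C_4$. Therefore
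\[
\min\ol H=\sup_j\big(\min\ol H_j-C_4j^{-1/3}\big).
\]
For a computable system, $\nu$-tables can be computed for every $\nu$. By \eqref{eq:alg} and the Lipschitz bound, the numbers $\min\ol H_j$ are computable, uniformly in $j$. So $\min\ol H$ is left-computable.

(ii) Adding a rational constant to $H$ adds it to $\ol H$, so we may assume that $0<\mu_*<1$. Let $\sM$ be a machine with input which reads $b_1\cdots b_k$ and then halts if and only if
\begin{equation}\label{eq:halt}
k\ge1\quad\text{and}\quad\frac{b_1+\dots+b_k+1}{k}<\mu_* .
\end{equation}
It does so by enumerating rationals with supremum $\mu_*$ until one of them exceeds this quotient. Put
\[
H_i(y,p,\om):=\max\{G_\sM(y,p,\om),\ |p|-3\}.
\]
This Hamiltonian is semialgebraic and belongs to $\cH_L$ for some $L$.

The bottom row of any halting triangle contains a whole input satisfying \eqref{eq:halt}. The expressions inside the parentheses in \eqref{eq:digit}, summed over its $k$ digits, telescope to at most $b_1+\dots+b_k+1<k\mu_*$. So one of these sites has score less than $\mu_*$. Lemma \ref{lem:sub} therefore applies almost surely with $\mu=\mu_*$. The function $v-\mu_*t$ is a subsolution which is nonpositive at $t=0$. Hence $\limsup_{t\to\infty}X^1_t(0,0)\le\mu_*$ almost surely, and $\ol H(0)\le\mu_*$.

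Conversely, let $0<\mu<\mu'<\mu_*$, and put
\[
b_l=\lfloor(l+1)\mu'\rfloor-\lfloor l\mu'\rfloor,\qquad s_l=l\mu'-\lfloor l\mu'\rfloor .
\]
Then $b_l+s_{l+1}-s_l=\mu'$. The quotient in \eqref{eq:halt} is at most $\mu'+2/k$, so $\sM$ halts on $b_1\cdots b_k$ for large $k$. Lemma \ref{lem:super} provides a supersolution $V-\mu t$. As in the proof of \eqref{eq:plateau}, we obtain $\ol H\ge\mu$ on $B(0,4)$. Outside this ball $H_i\ge1$, and hence $\ol H\ge1$. Letting $\mu\uparrow\mu_*$ gives $\min\ol H\ge\mu_*$.
\end{proof}

\section{Appendix}
The following inequality comes from \cite{FaS,BR}. We include its short proof.

\begin{lem}\label{lem:FS}
There is an absolute constant $C_0$ such that, for every nonconstant Lipschitz function $g$ of finitely many independent uniform variables on $[0,1]$,
\[
\Var g\,\log\frac{\Var g}{\sum_k(\E|\partial_kg|)^2}\le C_0\sum_k\E|\partial_kg|^2 .
\]
\end{lem}
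\begin{proof}
Let $d_k$ be the martingale differences of $g$ obtained by revealing the variables in order. Then $\sum_k\E d_k^2=\Var g$ and $\E|d_k|\le\E|\partial_kg|$. By orthogonality, $\sum_k\E|\partial_ld_k|^2=\E|\partial_lg|^2$ for each $l$. Jensen's inequality and the logarithmic Sobolev inequality on the cube give, whenever $d_k\ne0$,
\[
\E d_k^2\,\log\frac{\E d_k^2}{(\E|d_k|)^2}\le\Ent(d_k^2)\le C_0\sum_l\E|\partial_ld_k|^2 .
\]
Sum over $k$, and use $\sum_ka_k\log(a_k/b_k)\ge\big(\sum_ka_k\big)\log\big(\sum_ka_k/\sum_kb_k\big)$.
\end{proof}

\begin{lem}\label{lem:alg}
There is an algorithm, depending only on $n,m,L,K$, with the property \eqref{eq:alg}.
\end{lem}
\begin{proof}
Round each $\om_z$ down to a multiple of $1/\nu$. By (A3), the table then gives approximate values $T_i(y',p')$ of $H_i$ at all $y',p'\in\nu^{-1}\Z^n$ with $|p'|\le K$. Put
\[
\tilde H_i(y,p)=\min_{y',p'}\big\{T_i(y',p')+L|y-y'|+L|p-p'|\big\}.
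\]
The $T_i$ are bounded, so only boundedly distant $y'$ matter. The function $\tilde H_i$ is Lipschitz, and $|\tilde H_i-H_i|\le C/\nu$ for $|p|\le K$.

Let $\tilde w$ solve the system with the Hamiltonians $\tilde H_i$, the tabulated rates and the datum $\ell_p$. By Lemma \ref{lem:lip}, $w=S(\cdot)\ell_p$ solves the same system up to an error $C/\nu$. Hence $|\tilde w_i-w_i|\le Ct/\nu$.

The number $\tilde w_1(0,2^j)$ can be computed to any accuracy from finitely many of the rounded variables. Indeed, Picard iteration in the coupling term converges at an explicit factorial rate. It reduces the problem to single equations with explicit Lipschitz bounds, and monotone finite difference schemes approximate these with explicit error bounds \cite{CL,So1}. Averaging over the finitely many equally likely values of the rounded variables gives $-2^{-j}\E\tilde w_1(0,2^j)$ up to an error $1/\nu$. We take this approximation as $h_j(p)$.
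\end{proof}

\begin{thebibliography}{99}

\bibitem{AC} S. Armstrong, P. Cardaliaguet, \emph{Stochastic homogenization of quasilinear Hamilton--Jacobi equations and geometric motions}, J. Eur. Math. Soc. {\bf 20} (2018), 797--864.

\bibitem{ACS} S. N. Armstrong, P. Cardaliaguet, P. E. Souganidis, \emph{Error estimates and convergence rates for the stochastic homogenization of Hamilton--Jacobi equations}, J. Amer. Math. Soc. {\bf 27} (2014), 479--540.

\bibitem{ATY} S. N. Armstrong, H. V. Tran, Y. Yu, \emph{Stochastic homogenization of nonconvex Hamilton--Jacobi equations in one space dimension}, J. Differential Equations {\bf 261} (2016), 2702--2737.

\bibitem{AGT} J. Avigad, P. Gerhardy, H. Towsner, \emph{Local stability of ergodic averages}, Trans. Amer. Math. Soc. {\bf 362} (2010), 261--288.

\bibitem{BR} M. Bena\"im, R. Rossignol, \emph{Exponential concentration for first passage percolation through modified Poincar\'e inequalities}, Ann. Inst. Henri Poincar\'e Probab. Stat. {\bf 44} (2008), 544--573.

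\bibitem{BKS} I. Benjamini, G. Kalai, O. Schramm, \emph{First passage percolation has sublinear distance variance}, Ann. Probab. {\bf 31} (2003), 1970--1978.

\bibitem{Be} R. Berger, \emph{The undecidability of the domino problem}, Mem. Amer. Math. Soc. {\bf 66} (1966).

\bibitem{Bi} E. Bishop, \emph{An upcrossing inequality with applications}, Michigan Math. J. {\bf 13} (1966), 1--13.

\bibitem{CDI} I. Capuzzo-Dolcetta, H. Ishii, \emph{On the rate of convergence in homogenization of Hamilton--Jacobi equations}, Indiana Univ. Math. J. {\bf 50} (2001), 1113--1129.

\bibitem{Ch} S. Chatterjee, \emph{Superconcentration in surface growth}, arXiv:2103.09199.

\bibitem{Co} W. Cooperman, \emph{Slow periodic homogenization for Hamilton--Jacobi equations}, arXiv:2302.01879.

\bibitem{CL} M. G. Crandall, P.-L. Lions, \emph{Two approximations of solutions of Hamilton--Jacobi equations}, Math. Comp. {\bf 43} (1984), 1--19.

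\bibitem{CPW} T. S. Cubitt, D. P\'erez-Garc\'ia, M. M. Wolf, \emph{Undecidability of the spectral gap}, Nature {\bf 528} (2015), 207--211.

\bibitem{DSZ} A. Davini, R. Saona, B. Ziliotto, \emph{Stochastic homogenization of HJ equations: a differential game approach}, arXiv:2406.18404.

\bibitem{EL} H. Engler, S. M. Lenhart, \emph{Viscosity solutions for weakly coupled systems of Hamilton--Jacobi equations}, Proc. London Math. Soc. (3) {\bf 63} (1991), 212--240.

\bibitem{FaS} D. Falik, A. Samorodnitsky, \emph{Edge-isoperimetric inequalities and influences}, Combin. Probab. Comput. {\bf 16} (2007), 693--712.

\bibitem{Fe} B. Fehrman, \emph{Stochastic homogenization of monotone systems of viscous Hamilton--Jacobi equations with convex nonlinearities}, SIAM J. Math. Anal. {\bf 45} (2013), 2441--2476.

\bibitem{FeS} W. M. Feldman, P. E. Souganidis, \emph{Homogenization and non-homogenization of certain non-convex Hamilton--Jacobi equations}, J. Math. Pures Appl. {\bf 108} (2017), 751--782.

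\bibitem{Gao} H. Gao, \emph{Random homogenization of coercive Hamilton--Jacobi equations in 1d}, Calc. Var. Partial Differential Equations {\bf 55} (2016), Art. 30.

\bibitem{GZ} G. Garnier, B. Ziliotto, \emph{Percolation games}, arXiv:2110.12227.

\bibitem{HM} M. Hochman, T. Meyerovitch, \emph{A characterization of the entropies of multidimensional shifts of finite type}, Ann. of Math. (2) {\bf 171} (2010), 2011--2038.

\bibitem{IK} H. Ishii, S. Koike, \emph{Viscosity solutions for monotone systems of second-order elliptic PDEs}, Comm. Partial Differential Equations {\bf 16} (1991), 1095--1128.

\bibitem{Jin} G. Jin, \emph{Adding viscosity can destroy stochastic homogenization of quasiconvex Hamilton--Jacobi equations}, arXiv:2612.01450.

\bibitem{LPV} P.-L. Lions, G. Papanicolaou, S. R. S. Varadhan, \emph{Homogenization of Hamilton--Jacobi equations}, unpublished (1987).

\bibitem{MaN} I. Matic, J. Nolen, \emph{A sublinear variance bound for solutions of a random Hamilton--Jacobi equation}, arXiv:1206.2937.

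\bibitem{MT} H. Mitake, H. V. Tran, \emph{Homogenization of weakly coupled systems of Hamilton--Jacobi equations with fast switching rates}, Arch. Ration. Mech. Anal. {\bf 211} (2014), 733--769; arXiv:1204.2748.

\bibitem{QTY} J. Qian, H. V. Tran, Y. Yu, \emph{Min-max formulas and other properties of certain classes of nonconvex effective Hamiltonians}, Math. Ann. {\bf 372} (2018), 91--123.

\bibitem{Ra} T. Rad\'o, \emph{On non-computable functions}, Bell System Tech. J. {\bf 41} (1962), 877--884.

\bibitem{RT} F. Rezakhanlou, J. E. Tarver, \emph{Homogenization for stochastic Hamilton--Jacobi equations}, Arch. Ration. Mech. Anal. {\bf 151} (2000), 277--309.

\bibitem{Sh} N. Shiraishi, \emph{Frustration-freeness is decidable but unprovable}, arXiv:2611.07337.

\bibitem{So1} P. E. Souganidis, \emph{Approximation schemes for viscosity solutions of Hamilton--Jacobi equations}, J. Differential Equations {\bf 59} (1985), 1--43.

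\bibitem{So2} P. E. Souganidis, \emph{Stochastic homogenization of Hamilton--Jacobi equations and some applications}, Asymptot. Anal. {\bf 20} (1999), 1--11.

\bibitem{TY} H. V. Tran, Y. Yu, \emph{Optimal convergence rate for periodic homogenization of convex Hamilton--Jacobi equations}, arXiv:2112.06896.

\bibitem{Zi} B. Ziliotto, \emph{Stochastic homogenization of nonconvex Hamilton--Jacobi equations: a counterexample}, Comm. Pure Appl. Math. {\bf 70} (2017), 1798--1809.

\end{thebibliography}
\end{document}
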